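\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Effective Matsusaka theorem]{An effective Matsusaka theorem for normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem*{notation}{Notation}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\section{Introduction}

This paper gives an effective very ampleness theorem for ample line bundles on
arbitrary normal projective varieties. The effective base point free theorems of
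Koll\'ar \cite{K2}, Angehrn--Siu \cite{AS}, and Fujino \cite{F1} apply to a multiple
$mL$ when there is a log canonical pair $(X,\Delta)$ and we know a number $a$ such that
$aL-(K_X+\Delta)$ is nef. We remove both requirements. Our bound is polynomial in the
first two coefficients of the Hilbert polynomial of $L$, and it involves no invariant of
the singularities.

We prove two theorems. In the first, $X$ need not be $\mathbb Q$-Gorenstein or
Cohen--Macaulay.

\begin{thm}[Effective very ampleness]\label{main}
There is an absolute constant $\kappa$ with the following property. Let $X$ be a normal
complex projective variety of dimension $n\geq 1$, let $L$ be an ample line bundle on $X$,
and let $D\geq 2$ satisfy
$$
L^n\leq D,\qquad K_X\cdot L^{n-1}\leq D.
$$
Put $m_0=D^{2^{\kappa n^3}}$. Then
\begin{enumerate}
\item $mL$ is very ample for every $m\geq m_0$,
\item $H^i(X,mL)=0$ for every $i>0$ and $m\geq m_0$, and
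\item the ring $\bigoplus_{k\geq 0}H^0(X,kL)$ is generated in degrees at most $m_0$.
\end{enumerate}
\end{thm}

For log canonical pairs we obtain a much smaller exponent.

\begin{thm}[Log canonical pairs]\label{main2}
For every $n\geq 2$ there is a constant $A_n$ with the following property. Let
$(X,\Delta)$ be a projective log canonical pair of dimension $n$, let $L$ be an ample line
bundle on $X$, and let $D\geq 2$ satisfy
$$
L^n\leq D,\qquad (K_X+\Delta)\cdot L^{n-1}\leq D.
$$
Then $mL$ is very ample for every $m\geq A_nD^{3\cdot 2^{n-2}}$.
\end{thm}

The constant $A_n$ depends neither on the Cartier index of $K_X+\Delta$ nor on the
coefficients of $\Delta$.

\begin{rem}
For smooth $X$, the existence of some bound is Matsusaka's big theorem \cite{M}, in the
form due to Koll\'ar and Matsusaka \cite{KM}. Siu \cite{S1} made it effective, with an
exponent of order $4^n$. This was lowered to order $3^n$ by Demailly \cite{D} and to order
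$2^n$ by Siu \cite{S2}. All these theorems assume smoothness. Theorem \ref{main2} reaches
Siu's order $2^n$ for all log canonical pairs.

For singular varieties, Koll\'ar \cite{K1} proved boundedness theorems in low dimension.
Birkar \cite{B} proved, without explicit bounds, that nef divisors of bounded degree
descend to bounded birational models. Theorem \ref{main} bounds $X$ itself, and does so
effectively. With $m=\lceil m_0\rceil$, it embeds $X$ with degree at most $m^nD$. In
particular, at every point of $X$ the multiplicity is at most $m^nD$ and the Seshadri
constant of $L$ is at least $1/m$.
\end{rem}

\begin{rem}
We do not claim that the exponents are optimal. Fujita's conjectures concern the adjoint
bundles $K_X+mL$ on smooth varieties and ask for bounds depending only on $n$. A proof of
the freeness conjecture has been announced in \cite{O}; we do not use it. Our theorems do
not settle the very ampleness conjecture.
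\end{rem}

\begin{say}
We explain why a new argument is needed. The usual method writes $mL$ as
$K_X+\Delta+N$ with $N$ ample, and lifts sections from a subscheme by a vanishing theorem.
On an arbitrary normal variety no such theorem applies to $mL$. Vanishing holds only for
the twists of $\cK=f_*\omega_Y$, where $f\colon Y\to X$ is a resolution. We can embed $\cK$
in a multiple of $L$, but the sections obtained in this way may all vanish along the
singular locus.

We use the module $M=\bigoplus_{k\geq 1} H^0(X,\cK\otimes L^k)$ differently. Since $X$ is
normal, the section ring of $L$ is the set of solutions $t\in M$ of a single linear
congruence $vt\equiv 0 \pmod{uM}$. Suppose that we have found sections
$z_1=u,z_2,\dots,z_j$, and that we want one more to cut down their common zero set. A
dimension count gives many solutions of the congruence modulo $z_2^2,\dots,z_j^2$. Such a
solution can be corrected to an exact one, provided that each $z_i$ kills the $z_i$-power
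torsion of a certain quotient of $M$. Corrections of this kind are familiar from work on
uniform Artin--Rees bounds (cf.~\cite{Hu}).

The main difficulty is to give the new section the same torsion property while keeping its
degree under control. For this we make a polynomial ring act on a thickening of the zero
set, with denominators of bounded order. The torsion is then bounded by linear algebra.
\end{say}

Section \ref{sec2} contains the proofs. Section \ref{sec3} is an appendix, in which we
state the results that we quote. We use the Kawamata--Viehweg and Nadel vanishing theorems
and Castelnuovo--Mumford regularity freely (see \cite{L}).

\begin{notation}
The ground field is $\mathbb C$, and varieties are irreducible. In a pair $(X,\Delta)$, the
boundary $\Delta$ is an effective $\mathbb Q$-divisor. A \emph{polarized variety} $(X,L)$ is
a normal projective variety with an ample line bundle. For $B\geq 2$ and $n=\dim X$, we say
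that it has \emph{size at most $B$} if $L^n\leq B$ and $K_X\cdot L^{n-1}\leq B$. A point
has size at most $2$.

Pull-backs of $L$ are again written $L$. We put $\mathcal F(k)=\mathcal F\otimes L^k$, and
$\deg W=L^{\dim W}\cdot W$ for a subvariety $W$. The sheaf $\cK=f_*\omega_Y$ is independent
of the resolution $f\colon Y\to X$. It is a subsheaf of $\cO_X(K_X)$, equal to it on the
smooth locus, and $H^i(X,\cK(k))=0$ for $i,k>0$. We put
$$
R=\bigoplus_{k\geq 0}H^0(X,kL),\qquad M=\bigoplus_{k\geq 1}H^0(X,\cK(k)).
$$

The letter $\kappa$ denotes an absolute constant, which may grow from one statement to the
next. A number is \emph{$B$-bounded} if its absolute value is at most $B^{\kappa^n}$. If
$B'$ is $B$-bounded, then $B'$-bounded numbers are $B$-bounded. Within each proposition or
lemma, we use this rule a number of times that is independent of $n$.

We write $\varphi(k)=O(k^{d-1})$ if there is a $B$-bounded number $B'$ such that
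$|\varphi(k)|\leq B'k^{d-1}$ for all $k\geq B'$. The value $d=0$ is allowed.
\end{notation}

\section{Proof of the main theorems}\label{sec2}

We deduce the theorems from four propositions. The first recovers $R$ from $M$.

\begin{prop}\label{start}
Let $(X,L)$ be a polarized variety of dimension $n\geq 1$ and size at most $B$. Put
$b=n^2+n+1$.
\begin{enumerate}
\item We have $K_X\cdot L^{n-1}\geq -bL^n$. There are an integer $a$ with
$$0<a\leq 2n(b+1)B+n+2$$
and a nonzero section $\sigma$ of $\cO_X(aL-K_X)$. Moreover,
$h^0(X,\cK(k))\leq (k+a)^nL^n+n$ for $k\geq 0$.
\item There are nonzero $s,s'\in M_b$ such that the elements $u=\sigma s$ and
$v=\sigma s'$ of $R_{a+b}$ satisfy
$$
\{t\in M_{k+b}\mid vt\in uM\}=R_k\cdot s\qquad (k\geq 0).
$$
\end{enumerate}
\end{prop}

We fix $\sigma$, $s$, $u$, and $v$ as above. For homogeneous elements $z_1,\dots,z_j\in R$,
let $X_j$ be their reduced common zero set. Let $V_j$ be the normalization of $X_j$, which
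may be disconnected.

\begin{defn}\label{adm}
A sequence $z_1,\dots,z_j$ of homogeneous elements of positive degree is \emph{admissible}
if $z_1=u$ and the following hold for $2\leq i\leq j$.
\begin{enumerate}
\item The section $z_i$ vanishes identically on no component of $X_{i-1}$.
\item Every element of $M/(v,z_1,z_2^2,\dots,z_{i-1}^2)M$ that is killed by $z_i^2$ is
killed by $z_i$.
\end{enumerate}
In this case $X_j$ has pure dimension $n-j$ for $j\leq n$, and it is empty for $j=n+1$.
\end{defn}

The next proposition is the heart of the paper.

\begin{prop}\label{key}
Let $(X,L)$ be a polarized variety of dimension $n$ and size at most $B$. Let
$z_1,\dots,z_j$ be admissible, with $1\leq j\leq n$ and $\deg z_i\leq B$ for all $i$.
Assume that $qL$ is free on $V_j$ for some integer $1\leq q\leq B$. Then there is an
element $z_{j+1}$ of $B$-bounded degree such that $z_1,\dots,z_{j+1}$ is admissible.
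\end{prop}

\begin{prop}\label{va}
Let $(X,L)$ be a polarized variety of dimension at most $n$ and size at most $B$. Assume
that $eL$ is free for some integer $1\leq e\leq B$. Then $mL$ is very ample for every
$m\geq B^{\kappa^n}$, and $R$ is generated in degrees at most $B^{\kappa^n}$. Moreover,
$H^i(X,mL)=0$ for $i>0$ and $m\geq B^{\kappa^{n^2}}$.
\end{prop}

The last proposition is needed only for Theorem \ref{main2}. From now on, $A_n$ denotes a
constant depending only on $n$, which may change from line to line.

\begin{prop}\label{nef}
Put $\tau_1=0$, and $\tau_n=3\cdot 2^{n-2}-1$ for $n\geq 2$. Let $(X,L)$ be a polarized
variety of dimension $n\geq 1$ and size at most $D$. Then
$$
P\cdot C\leq A_nD^{\tau_n}\,(P\cdot L^{n-1})(L\cdot C)
$$
for every nef $\mathbb Q$-Cartier $\mathbb Q$-divisor $P$ and every curve $C$ on $X$.
\end{prop}

We first derive the theorems. Besides the propositions, we need Lemma \ref{filt} (3) below.
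Applied to powers of $z_1,\dots,z_j$ of a common degree, it bounds the sizes of the
components of $V_j$.

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $n$. Choose $\lambda(n-1)\geq 1$ such that, for every $D\geq 2$,
statement (1) holds with $m_0=D^{\lambda(n-1)}$ in all dimensions less than $n$. We can
take $\lambda(0)=1$.

Put $z_1=u$. Its degree and the sizes of the components of $V_1$ are $D$-bounded, by
Proposition \ref{start} and Lemma \ref{filt} (3). By the induction hypothesis, the
assumptions of Proposition \ref{key} hold for $j=1$ with $B$ equal to
$$
B_1=D^{\kappa^n\lambda(n-1)}.
$$

Suppose that they hold for some $j\leq n$ with $B=B_j$. Proposition \ref{key} gives
$z_{j+1}$, of $B_j$-bounded degree. We claim that, if $j<n$, the assumptions hold for $j+1$
with $B_{j+1}=B_j^{\kappa^n}$.

Let $W$ be a component of $X_{j+1}$ and $V$ its normalization. Some component $W'$ of the
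zero divisor of $z_{j+1}$ on $V_j$ maps onto $W$. The degree $\nu$ of the finite morphism
$W'\to W$ satisfies
$$
\nu\leq \deg W'\leq L^n\prod_{i=1}^{j+1}\deg z_i,
$$
so it is $B_j$-bounded. Since $qL$ is free on $W'$, taking norms from the normalization of
$W'$ shows that $\nu qL$ is free on $V$. The size of $(V,L)$ is $B_j$-bounded by Lemma
\ref{filt} (3). By Proposition \ref{va}, every multiple of $L$ beyond a $B_j$-bounded
number is very ample on $V$. Hence a single $B_j$-bounded multiple is free on all
components of $V_{j+1}$. This proves the claim.

After $n$ steps we have sections $z_1,\dots,z_{n+1}$ with no common zero. Thus $eL$ is free
for $e=\prod\deg z_i$. By Proposition \ref{va}, we can take
$$
\lambda(n)=\kappa^{n(n+2)}\lambda(n-1).
$$
So $\log\lambda(n)$ is at most an absolute constant times $n^3$, which proves (1). The same
application of Proposition \ref{va} gives (2) and (3).
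\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $\Delta$ is effective, $(X,L)$ has size at most $D$. The divisor $P=K_X+\Delta+2nL$
is nef by Theorem \ref{a-lc} (3), and $P\cdot L^{n-1}\leq(2n+1)D$. By Proposition
\ref{nef}, there is a positive integer $r\leq A_nD^{3\cdot 2^{n-2}}$ such that
$rL-(K_X+\Delta)$ is nef.

Put $e=r+n(n+1)/2+1$. By Theorem \ref{a-lc} (1) and (2), $eL$ is free and $H^i(X,kL)=0$ for
$i>0$ and $k\geq e$. If $m\geq(n+2)e$, then $(m-e)L$ is $0$-regular with respect to $eL$.
Hence $mL$ is very ample (see \cite[Example 1.8.22]{L}).
\end{proof}

It remains to prove the propositions. The way we obtain $\sigma$, from a bigness criterion
and Nadel vanishing, follows \cite{S1} and \cite{D}.

\begin{proof}[Proof of Proposition \ref{start}]
Apply Theorem \ref{a-as} to a resolution that is an isomorphism over the smooth locus of
$X$. It shows that the sections in $M_b$ have no common zero on the smooth locus and that
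they separate its points.

Now choose a resolution $f\colon Y\to X$ on which the movable part $H$ of $|K_Y+bL|$ is
free. Then $f_*H\sim K_X+bL$, and so
$$
0\leq H\cdot L^{n-1}=(K_X+bL)\cdot L^{n-1}\leq (b+1)B.
$$
Put $l=\lfloor 2n(b+1)B\rfloor+1$. By Theorem \ref{a-big} (1), $lL-2H$ is
$\mathbb Q$-linearly equivalent to an effective $\mathbb Q$-divisor $E$. By Nadel
vanishing,
$$
h^0\bigl(Y,\cO_Y(K_Y+(l+k)L-2H)\otimes\cJ(Y,E)\bigr)
$$
is a polynomial in $k$ of degree at most $n$ for $k\geq 1$. It is not the zero polynomial,
because $L$ is big. So it is nonzero at some $k$ with $1\leq k\leq n+1$. Pushing forward to
$X$, we find that $aL-K_X$ has a nonzero section $\sigma$, where $a=l+k-2b>0$.
Multiplication by $\sigma$ embeds $\cK$ in $\cO_X(a)$. The bound on $h^0(X,\cK(k))$ now
follows from Theorem \ref{a-big} (2).

For (2), choose nonzero $s,s'\in M_b$ whose zero divisors on $X$ have no common component.
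If $vt=ut'$, then $t/s=t'/s'$. This rational section of $kL$ is regular in codimension one,
so it lies in $R_k$ because $X$ is normal. Conversely, $v\cdot xs=u\cdot xs'$ for
$x\in R_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{va}]
We may assume that $\dim X=n\geq 1$. Take a finite morphism $\pi\colon X\to\mathbb P^n$
with $\pi^*\cO(1)=eL$, and let $S$ be the coordinate ring of $\mathbb P^n$. Fix $r$ with
$0\leq r<e$.

The sheaf $\mathcal G=\pi_*(\cK(-r))$ is $(n+1)$-regular. It therefore has a presentation
$$
\cO(-n-2)^{\beta_1}\to\cO(-n-1)^{\beta_0}\to\mathcal G\to 0,
$$
where $\beta_0=h^0(\mathcal G\otimes\cO(n+1))$ and $\beta_1\leq(n+1)\beta_0$. Both numbers
are $B$-bounded by Proposition \ref{start}. Duality for $\pi$ and normality of $X$ give
$$
\mathcal Hom(\mathcal G,\omega_{\mathbb P^n})
=\pi_*\mathcal Hom(\cK(-r),\cO_X(K_X))=\pi_*\cO_X(r).
$$
Hence $\bigoplus_lR_{r+le}$ is the kernel of a map $S^{\beta_0}\to S(1)^{\beta_1}$. By
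Theorem \ref{a-her}, it is generated over $S$ in degrees at most a $B$-bounded number
$l_0$. This gives the assertion about the generators of $R$.

Let $l>l_0$. The sheaf $\pi_*\cO_X(r+le)$ is the twist of a globally generated sheaf by
$\cO(1)$. So its global sections surject onto its restriction to any subscheme of length at
most two. The image of a length two subscheme of $X$ is such a subscheme. Hence $(r+le)L$
is very ample.

Finally, a submodule of $S^{\beta_0}$ generated in $B$-bounded degrees has a $B$-bounded
number of generators. We can therefore apply Theorem \ref{a-her} again, $n+1$ times in
succession. We obtain a free resolution of $\bigoplus_lR_{r+le}$ whose shifts are at most
$B^{\kappa^{n^2}}$. The vanishing follows.
\end{proof}

To prove Proposition \ref{key}, we break thickenings into sheaves of the following type. An
\emph{adjoint sheaf} on $X$ is a nonzero sheaf
$$
\cQ=g_*\cO_Z(K_Z+N).
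$$
Here $g\colon Z\to X$ is a morphism from a smooth projective variety, and $N$ is a Cartier
divisor such that $N-\Theta$ is ample for some simple normal crossing $\mathbb Q$-divisor
$\Theta$ with coefficients in $[0,1)$. The morphism $g$ factors through the normalization
$V$ of $W=g(Z)$. So we may also regard $\cQ$ as a torsion-free sheaf on $V$. Let $\rho$ be
its rank, and put $d=\dim W$.

\begin{lem}\label{adj}
We have $H^i(X,\cQ(l))=0$ for $i>0$ and $l\geq 0$. If $d\geq 1$, then
$$
\chi(\cQ(l))=\rho\deg W\,\frac{l^d}{d!}+\chi_1\frac{l^{d-1}}{(d-1)!}+\cdots,
\qquad \chi_1\geq\frac{\rho}{2}\,K_V\cdot L^{d-1}.
$$
\end{lem}

\begin{proof}
The first assertion follows from the relative and absolute Kawamata--Viehweg vanishing
theorems. By Riemann--Roch on a general complete intersection curve in $V$,
$$
\chi_1=\Bigl(c_1(\cQ)-\frac{\rho}{2}K_V\Bigr)\cdot L^{d-1}.
$$
The divisor $N$ is $\mathbb Q$-linearly equivalent to a simple normal crossing divisor with
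coefficients in $[0,1)$. So $\cO_Z(K_Z+N)$ is a direct summand of the push-forward of the
canonical sheaf of a desingularized cyclic cover (see \cite[\S 3]{EV}). Apply Theorem
\ref{a-wp} over a resolution of $V$. It shows that $\cQ\otimes\cO_V(-K_V)$ is nef on a very
general complete intersection curve. Hence $(c_1(\cQ)-\rho K_V)\cdot L^{d-1}\geq 0$.
\end{proof}

Part (1) of the next lemma is the global form of Skoda's theorem due to Ein and Lazarsfeld
\cite{EL}.

\begin{lem}\label{filt}
Let $x_1,\dots,x_r\in R_e$ be nonzero, where $1\leq r\leq n$ and $e\geq 1$. Put
$\mathfrak b=(x_1,\dots,x_r)$ and $k_0=re+1$. There is a quotient $\Phi=\cK/\cJ$ with the
following properties.
\begin{enumerate}
\item For $k\geq k_0$, the map $M_k\to H^0(X,\Phi(k))$ is surjective and its kernel is
contained in $\mathfrak bM$. The support of $\Phi$ is the zero set of $\mathfrak b$. If
$r=1$, then $\cJ=x_1\cK(-e)$.
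\item The sheaf $\Phi(k_0)$ has a filtration whose quotients are adjoint sheaves
$\cQ_1,\dots,\cQ_c$.
\item Suppose that $(X,L)$ has size at most $B$ and that $e\leq B$. Then $c$ and all
coefficients of the polynomials $\chi(\cQ_\alpha(l))$ are $B$-bounded. The normalization of
each $\Supp\cQ_\alpha$ has $B$-bounded size. In particular, so does the normalization of
each component of the zero set of $\mathfrak b$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a resolution $f\colon Y\to X$ with $\mathfrak b\cO_Y=\cO_Y(-G)$ for an effective
divisor $G$. Then $H=eL-G$ is free. By Kodaira's lemma we may assume that there is an
effective $\mathbb Q$-divisor $E$ on $Y$ such that $L-E$ is ample, $\lfloor E\rfloor=0$,
and $\Supp E$ is a simple normal crossing divisor containing $\Supp G$. Put
$\cJ=f_*\cO_Y(K_Y-rG)$.

Let $k\geq k_0$. Regard the $x_i$ as generating sections of $H$, and tensor their Koszul
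complex with $\cO_Y(K_Y+kL-rG)$. The result is exact, and its terms are direct sums of the
sheaves
$$
\cO_Y\bigl(K_Y+(k-re)L+iH\bigr),\qquad 0\leq i\leq r.
$$
These have no higher cohomology and no higher direct images. Hence $H^1(X,\cJ(k))=0$ and
$H^0(X,\cJ(k))\subset\mathfrak bM$. In particular $\cJ\subset\mathfrak b\cK$, and (1)
follows.

For $t\in[0,r]$, put $N_t=k_0L-\lfloor tG+E\rfloor$ and $\Theta_t=\{tG+E\}$. Then
$N_0=k_0L$ and $N_r=k_0L-rG$. The divisor
$$
N_t-\Theta_t=(L-E)+(r-t)eL+tH
$$
is ample. After a small perturbation of $E$, only one coefficient of $N_t$ jumps at any
given $t$. If the component $Z$ jumps at $t$, then $Z\not\subset\Supp\Theta_t$, and for
small $\varepsilon>0$ we have the exact sequence
$$
0\to\cO_Y(K_Y+N_t)\to\cO_Y(K_Y+N_{t-\varepsilon})\to\cO_Z(K_Z+N_t|_Z)\to 0.
$$
It remains exact under $f_*$, by relative vanishing. Discarding the zero quotients, we
obtain (2).

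For $0\leq l\leq n$, the numbers $\chi(\cQ_\alpha(l))$ are nonnegative integers, and
$$
\sum_\alpha\chi(\cQ_\alpha(l))=h^0(X,\Phi(k_0+l))\leq h^0(X,\cK(k_0+l)).
$$
The right-hand side is $B$-bounded by Proposition \ref{start}. Each $\chi(\cQ_\alpha(l))$
is a nonzero polynomial of degree less than $n$, so it is positive at one of these values
of $l$. This bounds $c$, and interpolation bounds the coefficients. Lemma \ref{adj} then
bounds the sizes.
\end{proof}

We also need a piece of linear algebra. Let $S=\mathbb C[T_0,\dots,T_d]$, where $d<n$ and
all the $T_i$ have the same degree $q$, with $1\leq q\leq B$.

\begin{lem}\label{lin}
Let $N$ be a graded $S$-module generated by a $B$-bounded number of homogeneous elements of
$B$-bounded degree. Assume that $\dim N_k=\varepsilon k^d+O(k^{d-1})$ for some real number
$\varepsilon$.
\begin{enumerate}
\item There is a nonzero homogeneous $\theta\in S$ of $B$-bounded degree that kills the
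torsion submodule of $N$.
\item Suppose that $N$ is torsion-free. If $N'\subset N$ is a graded submodule with
$\dim N'_k/k^d\to\varepsilon'$, then
$$\dim N'_k\leq\varepsilon'k^d+O(k^{d-1}),$$
and the error term is independent of $N'$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider first a graded free module $F$ whose rank and shifts are $B$-bounded. On each
residue class modulo $q$, and beyond a $B$-bounded number, $\dim F_k$ is a polynomial of
degree at most $d$ with $B$-bounded coefficients. Therefore
\begin{equation}\label{free}
\dim F_k/k^d\to\varepsilon'\quad\text{implies}\quad
\dim F_k=\varepsilon'k^d+O(k^{d-1}).
\end{equation}

Let $F\subset N$ be spanned by a maximal $S$-linearly independent subset of the generators.
Then $N/F$ is a finitely generated torsion module, so $\dim F_k/k^d\to\varepsilon$. By
\eqref{free}, $\dim(N/F)_k=O(k^{d-1})$. On the other hand, $\dim S_{lq}\geq l^d/d!$. Hence,
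for each generator $t$, the map $S_{lq}\to N/F$ given by multiplication by $t$ has a
nonzero kernel for some $B$-bounded $l$.

Choose a nonzero element in each of these kernels, and let $\theta$ be their product. Then
$\theta N\subset F$. Since $F$ is torsion-free, this proves (1).

In (2), $\theta$ embeds $N'$ in $F$. A suitable coordinate projection $F\to F'$ maps
$\theta N'$ injectively, with torsion cokernel. Apply \eqref{free} to $F'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
In this proof, ``bounded'' means $B$-bounded. Put $d=n-j$ and $V=V_j$, and put
$$
\mathfrak a=(z_1,z_2^2,\dots,z_j^2),\qquad \mathfrak d=(v)+\mathfrak a.
$$
Let $\delta$ be the sum of the degrees of the components of $X_j$.

Apply Lemma \ref{filt} to the powers of $z_1,\dots,z_j$ of degree $e=2\prod\deg z_i$. Thus
$\mathfrak b\subset(z_1^2,\dots,z_j^2)\subset\mathfrak a$. By Lemma \ref{adj}, the
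$R$-module
$$
\Gamma=\bigoplus_{k\geq k_0}H^0(X,\Phi(k))
$$
has a filtration $0=\Gamma^0\subset\Gamma^1\subset\dots\subset\Gamma^c=\Gamma$ with
quotients
$$
N^\alpha=\bigoplus_{k\geq k_0}H^0(X,\cQ_\alpha(k-k_0)).
$$
Call $\alpha$ \emph{large} if $\Supp\cQ_\alpha$ is a component of $X_j$, and \emph{small}
otherwise. If $\alpha$ is small, then $\dim N^\alpha_k=O(k^{d-1})$.

Choose $p_0,\dots,p_d\in H^0(V,qL)$ with no common zero. They define a finite morphism
$V\to\mathbb P^d$. For large $\alpha$, let $T_i$ act on $N^\alpha$ as $p_i$. Then
$N^\alpha$ is a torsion-free $S$-module. For $0\leq r<q$, the push-forward of
$\cQ_\alpha(r)$ to $\mathbb P^d$ is $d$-regular by Lemma \ref{adj}. So $N^\alpha$ is
generated in degrees less than $k_0+(d+1)q$. By Lemma \ref{filt} (3), it satisfies the
hypotheses of Lemma \ref{lin}.

\begin{step}[Counting sections]\label{s1}
Let $\cO_\eta$ be the semilocal ring of $X$ at the generic points of $X_j$, and let
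$\mathfrak m$ be its Jacobson radical. Fix a trivialization of $L$ over $\cO_\eta$. Every
homogeneous element of $\Gamma$ then has a germ in $\Phi_\eta=\Phi\otimes\cO_\eta$. For an
$\cO_\eta$-module $\Lambda$ of finite length, put
$$
\mu(\Lambda)=\frac1{d!}\sum_W\operatorname{length}(\Lambda_W)\deg W.
$$
Here $W$ runs over the components of $X_j$, and $\Lambda_W$ is the localization at the
generic point of $W$. The function $\mu$ is additive, and
$\dim\Gamma_k=\mu(\Phi_\eta)k^d+O(k^{d-1})$.

Let $l_1,\dots,l_r$ be bounded integers, with $r\leq n+1$. We claim that, for every
submodule $\Lambda\subset\Phi_\eta^{\oplus r}$,
\begin{equation}\label{upper}
\dim\Bigl\{t\in\bigoplus_{i=1}^r\Gamma_{k+l_i}\Bigm| t_\eta\in\Lambda\Bigr\}
\leq\mu(\Lambda)k^d+O(k^{d-1}).
\end{equation}
Filter $\Phi^{\oplus r}$ so that the $rc$ quotients are copies of the $\cQ_\alpha$. It is
enough to prove the same estimate for elements of $N^\alpha$ whose germs lie in a submodule
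$\Lambda'\subset(\cQ_\alpha)_\eta$. This is clear for small $\alpha$. For large $\alpha$,
$\Lambda'$ is a vector subspace over the function field of $\Supp\cQ_\alpha$. So it is the
generic stalk of a saturated subsheaf of $\cQ_\alpha$ on $V$. The sections of this subsheaf
form an $S$-submodule $N'\subset N^\alpha$ with $\dim N'_k/k^d\to\mu(\Lambda')$. Lemma
\ref{lin} (2) proves the claim.

We record two consequences. First, let $V_W$ be the normalization of a component $W$ of
$X_j$. Choose $\alpha$ with $\Supp\cQ_\alpha=W$, and a nonzero homogeneous $t\in N^\alpha$
of degree at most $k_0+n$. Multiply sections on $V_W$ by $t$, and take for $\Lambda'$ the
line spanned by $t_\eta$. We obtain
\begin{equation}\label{onV}
h^0(V_W,kL)\leq\deg W\,\frac{k^d}{d!}+O(k^{d-1}).
\end{equation}

Second, let $\mathfrak e$ be one of the ideals $R$, $\mathfrak a$, $\mathfrak d$. Then
\begin{equation}\label{ideal}
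\dim(\mathfrak e\Gamma)_k=\mu(\mathfrak e\Phi_\eta)k^d+O(k^{d-1}).
\end{equation}
The upper bound is \eqref{upper}. For the lower bound, let $f_1,\dots,f_r$ be the given
generators of $\mathfrak e$. Apply \eqref{upper} to the kernel of the surjection
$\bigoplus_i\Gamma_{k-\deg f_i}\to(\mathfrak e\Gamma)_k$, taking for $\Lambda$ the kernel
of $\Phi_\eta^{\oplus r}\to\mathfrak e\Phi_\eta$.
\end{step}

\begin{step}[Correcting approximate solutions]\label{s2}
Let $t\in M_{k+b}$ satisfy $vt\in\mathfrak aM$. We show that
\begin{equation}\label{correct}
t\in R_k\cdot s+(z_2,\dots,z_j)M.
\end{equation}
Put $\mathfrak a_i=(z_1,z_2^2,\dots,z_i^2)$. Suppose that $vt\in\mathfrak a_iM$ with
$i\geq 2$, and write $vt\equiv z_i^2t_1$ modulo $\mathfrak a_{i-1}M$. Then $z_i^2$ kills
the class of $t_1$ in $M/((v)+\mathfrak a_{i-1})M$. By Definition \ref{adm} (2),
$z_it_1\equiv vt_2$ modulo $\mathfrak a_{i-1}M$ for some homogeneous $t_2$. Therefore
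$$
v(t-z_it_2)\in\mathfrak a_{i-1}M.
$$
Do this for $i=j,\dots,2$. After changing $t$ by an element of $(z_2,\dots,z_j)M$, we have
$vt\in uM$. Now \eqref{correct} follows from Proposition \ref{start} (2).
\end{step}

\begin{step}[Almost all sections on $V$ extend to $X$]\label{s3}
Let $R_k|_V$ be the image of $R_k$ in $H^0(V,kL)$. We show that
\begin{equation}\label{many}
\dim R_k|_V\geq\delta\,\frac{k^d}{d!}-O(k^{d-1}).
\end{equation}
Put
\begin{gather*}
\Sigma_k=\{t\in\Gamma_{k+b}\mid vt\in\mathfrak a\Gamma\},\qquad
\Lambda=\{t\in\Phi_\eta\mid vt\in\mathfrak a\Phi_\eta\},\\
\Lambda_0=\Lambda\cap\bigl(\mathfrak ms+(z_2,\dots,z_j)\Phi_\eta\bigr).
\end{gather*}
Multiplication by $v$ identifies $\Gamma_{k+b}/\Sigma_k$ with a graded piece of
$\mathfrak d\Gamma/\mathfrak a\Gamma$. It also identifies $\Phi_\eta/\Lambda$ with
$\mathfrak d\Phi_\eta/\mathfrak a\Phi_\eta$. So \eqref{ideal} gives
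$$
\dim\Sigma_k=\mu(\Lambda)k^d+O(k^{d-1}).
$$
By \eqref{upper}, the image of $\Sigma_k$ in $\Lambda/\Lambda_0$ has dimension at least
$\mu(\Lambda/\Lambda_0)k^d-O(k^{d-1})$.

The germ of $s$ lies in $\Lambda$, since $vs=us'$. Let $t\in\Sigma_k$. By Lemma \ref{filt}
(1), it lifts to some $\tilde t\in M_{k+b}$, and $v\tilde t\in\mathfrak aM$. By
\eqref{correct}, the class of $t$ in $\Lambda/\Lambda_0$ equals the class of $xs$ for some
$x\in R_k$. This class depends only on $x|_V$. Hence the image of $\Sigma_k$ has dimension
at most $\dim R_k|_V$.

It remains to see that $(\Lambda/\Lambda_0)_W\neq 0$ for every component $W$ of $X_j$.
Suppose not. By Nakayama's lemma, $s$ lies in $(z_2,\dots,z_j)\Phi_W$. Since
$\cJ\subset\mathfrak b\cK$, we get
$$
s\in(z_1^2,z_2,\dots,z_j)\cK_W.
$$
Multiplying by $\sigma$ gives $z_1\in(z_1^2,z_2,\dots,z_j)$ in $\cO_{X,W}$, and hence
$z_1\in(z_2,\dots,z_j)$. This is impossible, because $z_1,\dots,z_j$ is a system of
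parameters of the $j$-dimensional local ring $\cO_{X,W}$. We have proved \eqref{many}.
\end{step}

\begin{step}[Extending the $p_i$ with a denominator]\label{s4}
Let $U_k\subset H^0(V,kL)$ be the image of the space of those $x\in R_k$ that vanish on
$\Supp\cQ_\alpha$ for every small $\alpha$. By Lemma \ref{filt} (3) and Theorem \ref{a-big}
(2), this vanishing imposes $O(k^{d-1})$ conditions. By \eqref{onV} and \eqref{many}, $U_k$
has codimension $O(k^{d-1})$ in $H^0(V,kL)$. Hence the space
$$
\{\gamma\in U_k\mid p_i\gamma\in U_{k+q}\ \text{for}\ 0\leq i\leq d\}
$$
has dimension at least $\delta k^d/d!-O(k^{d-1})$. By \eqref{onV}, the sections that vanish
on a given component of $V$ form a space of dimension at most
$(\delta-1)k^d/d!+O(k^{d-1})$. So, for some bounded $k$, we can choose such a $\gamma$ that
is nonzero on every component of $V$. We may assume that $k\geq k_1$, where
$k_1=k_0+2\max_i\deg z_i$.

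Lift $\gamma$ and the $p_i\gamma$ to $X$. We obtain $w\in R_k$ and
$y_0,\dots,y_d\in R_{k+q}$ with the following properties.
\begin{itemize}
\item The section $w$ is nonzero on every component of $V$, and $y_i=p_iw$ on $V$.
\item The sections $w$ and $y_i$ kill $N^\alpha$ for every small $\alpha$.
\end{itemize}
\end{step}

\begin{step}[An action of $S$ on the thickening]\label{s5}
Let $\overline\Gamma$ and $\overline\Gamma{}^\alpha$ be the images of $\Gamma$ and
$\Gamma^\alpha$ in $\Gamma[1/w]$. Multiplication by $w$ is injective on $N^\alpha$ for
large $\alpha$ and zero for small $\alpha$. Hence the kernel of $\Gamma\to\overline\Gamma$
is killed by $w^c$.

Let $T_i$ act on $\Gamma[1/w]$ as $y_i/w$, and put
$$
\Omega^\alpha=\sum_{\beta\leq\alpha}w^\beta\,\overline\Gamma{}^\beta,\qquad
\Omega=\Omega^c.
$$
These are graded $R$-modules, and
$w^c\overline\Gamma\subset\Omega\subset\overline\Gamma$.

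Let $t\in\Gamma^\alpha$. If $\alpha$ is large, choose $t'\in\Gamma^\alpha$ whose class in
$N^\alpha$ is $p_i$ times the class of $t$. If $\alpha$ is small, put $t'=0$. In both cases
$y_it-wt'\in\Gamma^{\alpha-1}$, and so
$$
T_i(w^\alpha t)-w^\alpha t'=w^{\alpha-1}(y_it-wt')\in\Omega^{\alpha-1}.
$$
Thus every $\Omega^\alpha$ is an $S$-module.

Multiplication by $w^\alpha$ induces an $R$-linear surjection
\begin{equation}\label{onto}
N^\alpha\to\Omega^\alpha/\Omega^{\alpha-1}.
\end{equation}
For large $\alpha$, it is $S$-linear by the formula above. For small $\alpha$, its target
is zero because $w\Gamma^\alpha\subset\Gamma^{\alpha-1}$. Since $c$ and $\deg w$ are
bounded, $\Omega$ is generated over $S$ by a bounded number of elements of bounded degree.

For large $\alpha$, $w$ acts injectively, and hence bijectively, on the finite-dimensional
vector space $N^\alpha\otimes_S\Frac S$. By \eqref{onto}, it acts surjectively on
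$\Omega\otimes_S\Frac S$.
\end{step}

\begin{step}[Construction of $z_{j+1}$]\label{s6}
Consider $N=\Omega/\mathfrak d\Omega$, on which $R$ and $S$ act and commute. By Step
\ref{s5}, $w$ acts surjectively, and hence bijectively, on $N\otimes_S\Frac S$.

Since $w$ is a unit of $\cO_\eta$, the elements of the kernel of $\Gamma\to\overline\Gamma$
have zero germ. By \eqref{upper}, this kernel has dimension $O(k^{d-1})$ in degree $k$. So
\eqref{ideal} holds with $\overline\Gamma$ in place of $\Gamma$. It then holds with
$\Omega$ in place of $\Gamma$, because $w$ is injective on $\overline\Gamma$ and
$w^c\mathfrak e\overline\Gamma\subset\mathfrak e\Omega\subset\mathfrak e\overline\Gamma$.
Therefore
$$
\dim N_k=\mu(\Phi_\eta/\mathfrak d\Phi_\eta)k^d+O(k^{d-1}).
$$
By Lemma \ref{lin} (1), there is a nonzero homogeneous polynomial $\theta(T_0,\dots,T_d)$,
of bounded degree $l$ in the $T_i$, that kills the $S$-torsion of $N$. Put
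$$
z=w^{2c}\,\theta(y_0,\dots,y_d)\in R.
$$
Its degree is bounded. On $V$ it equals $w^{2c+l}\theta(p_0,\dots,p_d)$. Every component of
$V$ maps onto $\mathbb P^d$, so $z$ is nonzero on every component. On $N$, the element $z$
acts as $w^{2c+l}\theta(T_0,\dots,T_d)$. Hence it acts bijectively on $N\otimes_S\Frac S$.

We claim that $z$ kills all $z$-power torsion in $\Gamma/\mathfrak d\Gamma$. Multiplication
by $w^c$ gives an $R$-linear map $\Gamma\to\Omega$. It also gives an $R$-linear map
$\Omega\to\Gamma$, since $w^c$ kills the kernel of $\Gamma\to\overline\Gamma$. These induce
maps
$$
\Gamma/\mathfrak d\Gamma\xrightarrow{\ \varphi\ }N\xrightarrow{\ \psi\ }
\Gamma/\mathfrak d\Gamma,\qquad\psi\varphi=w^{2c}.
$$
If a power of $z$ kills $t$, then $\varphi(t)$ is $S$-torsion. So
$\theta(y_0,\dots,y_d)\varphi(t)=0$. Applying $\psi$, we get $zt=0$, as claimed.

By Lemma \ref{filt} (1), the modules $M/\mathfrak dM$ and $\Gamma/\mathfrak d\Gamma$
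coincide in degrees at least $k_1$. Also $\deg z\geq k_1$. If $t\in M/\mathfrak dM$ is
killed by $z^4$, the claim applies to $zt$ and gives $z^2t=0$. Thus $z_{j+1}=z^2$ satisfies
both conditions of Definition \ref{adm}.
\end{step}
This completes the proof of Proposition \ref{key}.
\end{proof}

We finish with the numerical estimate used for log canonical pairs.

\begin{proof}[Proof of Proposition \ref{nef}]
The case $n=1$ is trivial, so let $n\geq 2$. We use Proposition \ref{start} with $B=D$. We
saw in its proof that $M_b$ separates smooth points. So we can choose
$s_0,\dots,s_n\in M_b$ that define a generically finite rational map to $\mathbb P^n$. Put
$u_i=\sigma s_i\in R_e$, where $e=a+b\leq A_nD$, and put $t_i=u_i/u_0$.

On the smooth locus, $u_0^{n+1}dt_1\wedge\dots\wedge dt_n$ is a nonzero regular section of
$K_X+(n+1)eL$. Its product with $u_0\sigma$ is an element $h\in R$ of degree
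$e'\leq A_nD$. Let $U$ be the affine open set where $h\neq 0$.

On the smooth locus of $U$, the $dt_i$ form a basis of the cotangent sheaf. Since $U$ is
normal, the dual vector fields are commuting derivations $\partial_i$ of $\cO(U)$. For
$x\in U$, Taylor expansion with respect to the $\partial_i$ gives a surjection from the
$n$-dimensional domain $\widehat{\cO}_{X,x}$ onto a power series ring in $n$ variables.
This surjection must be an isomorphism. Hence $U$ is smooth and $(u_0:\dots:u_n)$ is
\'etale on $U$.

Suppose first that $C$ meets $U$. Take a resolution $Y\to X$ that is an isomorphism over
$U$ and on which the map becomes a morphism $\pi\colon Y\to\mathbb P^n$. Put
$H=\pi^*\cO(1)$. Then $eL-H$ is linearly equivalent to an effective divisor disjoint from
$U$. Let $C'$ be the strict transform of $C$. The curve $C_0=\pi(C')$ has degree
$d_0\leq e(L\cdot C)$.

For general $g\in\operatorname{PGL}_{n+1}$, the curve $\pi^{-1}(gC_0)$ has class
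$d_0H^{n-1}$, by Kleiman's transversality theorem. Let $g$ tend to the identity along a
general curve. The limit is an effective cycle of the same class. It contains $C'$, because
$\pi$ is \'etale at the general point of $C'$. Since $P$, $H$, and $L$ are nef,
$$
P\cdot C\leq d_0\,P\cdot H^{n-1}\leq e^n(P\cdot L^{n-1})(L\cdot C).
$$
This is the required bound, because $n\leq\tau_n$.

Suppose next that $C$ lies in a component $W$ of $\{h=0\}$. Let $V$ be the normalization of
$W$. We show that $(V,L)$ has size at most $A_nD^2$. Apply Lemma \ref{filt} with $r=1$ and
$x_1=h$. Then
$$
\sum_\alpha\chi(\cQ_\alpha(l))=\chi(\cK(l+e'+1))-\chi(\cK(l+1)).
$$
On the right, the coefficients of $l^{n-1}$ and $l^{n-2}$ are at most $A_nD^2$. The first
of these bounds gives $\sum\rho_\alpha\deg(\Supp\cQ_\alpha)\leq A_nD^2$, where the sum is
over the sheaves with support of dimension $n-1$ and $\rho_\alpha$ is the rank. For each of
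these sheaves, Lemma \ref{adj} and Proposition \ref{start} (1) give
$$
\chi_1\geq-\frac b2\,\rho_\alpha\deg(\Supp\cQ_\alpha).
$$
The other sheaves contribute nonnegatively to the coefficient of $l^{n-2}$. So each of
these numbers $\chi_1$ is at most $A_nD^2$. The bound on the size of $(V,L)$ now follows
from Lemma \ref{adj}.

We also have $P\cdot L^{n-2}\cdot W\leq e'\,P\cdot L^{n-1}$. Apply the proposition in
dimension $n-1$ to a curve in $V$ that maps onto $C$. We obtain
$$
P\cdot C\leq A_nD^{2\tau_{n-1}+1}(P\cdot L^{n-1})(L\cdot C).
$$
Since $2\tau_{n-1}+1\leq\tau_n$, the proposition follows by induction.
\end{proof}

\section{Appendix}\label{sec3}

We state here, in the form in which they are used, the results quoted in Section
\ref{sec2}. The first is a special case of Koll\'ar's version of the Angehrn--Siu theorem.

\begin{thm}[{\cite{AS}, \cite[Theorems 5.8 and 5.9]{K3}}]\label{a-as}
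Let $Y$ be a smooth projective variety of dimension $n$, and let $L$ be a nef and big line
bundle on $Y$. Let $Y^0\subset Y$ be an open set such that $L^{\dim Z}\cdot Z\geq 1$ for
every subvariety $Z$ meeting $Y^0$. If $b>n(n+1)$ is an integer, then $|K_Y+bL|$ has no
base point in $Y^0$ and separates the points of $Y^0$.
\end{thm}

\begin{thm}[{\cite[Theorems 1.1 and 3.2]{F1}, \cite[Theorem 1.1]{F2}}]\label{a-lc}
Let $(X,\Delta)$ be a projective log canonical pair of dimension $n$. Let $L$ be an ample
line bundle and $N$ a line bundle on $X$.
\begin{enumerate}
\item If $N-(K_X+\Delta)-rL$ is nef for some $r>n(n+1)/2$, then $N$ is free.
\item If $N-(K_X+\Delta)$ is ample, then $H^i(X,N)=0$ for $i>0$.
\item The divisor $K_X+\Delta+2nL$ is nef.
\end{enumerate}
\end{thm}

\begin{thm}\label{a-big}
Let $Y$ be a projective variety of dimension $d$.
\begin{enumerate}
\item If $N_1$ and $N_2$ are nef divisors with $N_1^d>d\,N_1^{d-1}\cdot N_2$, then
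$N_1-N_2$ is big.
\item If $N$ is an ample line bundle, then $h^0(Y,N)\leq N^d+d$.
\end{enumerate}
\end{thm}

Part (1) is Siu's criterion (see \cite[Theorem 2.2.15]{L}). Part (2) is classical
(cf.~\cite{KM}). Indeed, the image of the map defined by $|N|$ is nondegenerate, has
dimension at most $d$, and has degree at most $N^d$.

\begin{thm}[{\cite[Theorem III]{V}}]\label{a-wp}
Let $g\colon Z\to V$ be a surjective morphism of smooth projective varieties. Then
$g_*\omega_{Z/V}$ is weakly positive. In particular, its restriction to a curve that lies
in its locally free locus and passes through a very general point is nef.
\end{thm}

\begin{thm}[{\cite{He}; see \cite[Section 3]{As}}]\label{a-her}
Consider $\beta\geq 1$ homogeneous linear equations, in any number of unknowns, over a
polynomial ring in $N$ variables over a field. Assume that the coefficients have degree at
most $\delta$, where $\delta\geq 1$. Then the module of solutions is generated by solutions
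of degree at most $(2\beta\delta)^{2^N}$.
\end{thm}

\end{document}
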